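# Bootstrap inference for projection parameters and principal components when the dimension is proportional to the sample size

Claude

*Autonomous unpublished manuscript*

## Abstract

The best linear predictor of an outcome is well defined whether or not a linear model holds. It has remained open how many covariates inference on its coefficients can tolerate. With $N$ observations and $d$ covariates, the best available guarantee requires $d\log^2N=o(N)$. We determine the correct order. Over distributions with bounded kurtosis, a contrast of the coefficients can be estimated efficiently if and only if $d=o(N)$. With slightly more than four moments, we obtain confidence intervals with asymptotically exact coverage and length of order $N^{-1/2}$ whenever $d$ is at most a small constant multiple of $N$. No sparsity, linearity of the regression function, or independence among the covariates is assumed. The intervals come from a bootstrap with complex weights. Our general results apply to analytic functionals of a mean. They also extend efficient estimation of linear functionals of principal components from Gaussian data to data with bounded kurtosis.

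## 1 Introduction

Linear regression is routinely applied when the regression function is not linear. The target is then the *projection parameter* $\beta=\{E(XX^\top)\}^{-1}E(XY)$ (White, 1980; Buja et al., 2019). For a fixed number of covariates, least squares and the sandwich variance give valid inference for any contrast $c^\top\beta$. When the number of covariates $d$ grows with the sample size $N$, least squares can have bias of order $d/N$. This exceeds the standard error long before consistency is lost.

A series of papers has raised the dimension that can be tolerated. Mammen (1993) studied the pairs and wild bootstraps with growing $d$. Kuchibhotla et al. (2020) justified the normal approximation for $d=o(N^{1/2})$, up to logarithms. Chang et al. (2023) reached $d=o(N^{2/3})$ by an analytic bias correction, and Lin et al. (2024) reached the same exponent with the jackknife. To our knowledge the strongest result is that of Chang and Kuchibhotla (2026), who allow $d\log^2N=o(N)$ under fourth moment conditions.

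When $d$ is proportional to $N$, the usual bootstraps fail even in a correctly specified model (El Karoui and Purdom, 2018). Positive results in that regime use more structure. Examples are a nearly correct linear model (Cattaneo et al., 2018), a Gaussian design or known covariance matrix (Chen et al., 2024), and independent whitened coordinates (Mestre, 2008). There is a similar gap for principal components. Koltchinskii et al. (2020) estimate their linear functionals efficiently when the effective rank is $o(N)$, but only for Gaussian data. The general theory of Koltchinskii and Li (2026) needs effective rank at most $N^a$ with $a<1$.

Our use of the bootstrap to correct bias is in the spirit of the analysis of Tang and Westling (2024), which builds on Cattaneo and Jansson (2018, 2022). They show that the remainder of an estimator need not be negligible if the bootstrap reproduces it. In their average density example, one of the reproduced terms is the diagonal of a $V$-statistic. They also observe that the bootstrap sampling distribution need only match the moments that enter the expansion. Two steps of our argument resemble these ideas. First, we choose bootstrap weights whose moments cancel the diagonal terms of every order. Second, we show that the remainder left over, which is not negligible when $d\asymp N$, is reproduced by a Gaussian sampling distribution that matches only two moments of the data.

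Our contributions are: (1) a risk bound for analytic functionals of a mean that depends on the data distribution only through its covariance; (2) a central limit theorem and a consistent bootstrap variance in a regime where the estimator need not be asymptotically linear; (3) the sharp dimension condition for efficient estimation of projection parameters, and valid intervals for $d\le\gamma_0N$; and (4) the corresponding upper bounds for principal components of non-Gaussian data. We do not determine the best constant $\gamma_0$.

Several ingredients are not new. Our point estimator turns out to equal the $U$-statistic Taylor estimator of Zhou et al. (2021) and Chang and Kuchibhotla (2026), which is related to those of Robins et al. (2008) and Kong and Valiant (2018). Our variance estimator equals the unbiased one studied by Wang and Lindsay (2014). Imaginary noise is used for bias correction by Stefanski and Cook (1995). The link between degenerate $U$-statistics and Gaussian polynomials is classical (Dynkin and Mandelbaum, 1983), as is the replacement argument for multilinear forms (Rotar, 1979; Mossel et al., 2010). What we add is the bootstrap representation and the analysis up to proportional dimension.

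Section 2 defines the estimator and the bootstrap. Section 3 gives the general results, and Section 4 verifies their conditions for second-moment matrices. Section 5 treats the two applications, and Section 6 concludes. Proofs are in the Supplementary Material.

## 2 Estimation and bootstrap framework

### 2.1 Statistical setup

Let $W_1,\dots,W_n$ be IID copies of $W\in\mathbb R^p$, with mean $\theta_0$ and finite second moments. Put $\xi=W-\theta_0$ and $\xi_i=W_i-\theta_0$. The target is $\psi_0=T(\theta_0)$ for a known function $T$. All of these objects, including $p$, may change with $n$. A limit that holds along every sequence satisfying our conditions therefore holds uniformly under those conditions.

We fix a norm $\|\cdot\|$ on $\mathbb C^p$. It may depend on the unknown distribution, since the estimator does not use it. We write $|\cdot|$ for the Euclidean norm, $\mathrm i$ for the imaginary unit, and $(n)_j=n(n-1)\cdots(n-j+1)$.

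Let $G$ be a centered Gaussian vector with the covariance of $W$, and define
$$
w=E\|G\|,\qquad \nu=\sup_\ell E|\ell(\xi)|^2 .
$$
The supremum is over complex linear functionals of norm at most one. Let $T_j$ be the homogeneous term of degree $j$ in the Taylor series of $z\mapsto T(\theta_0+z)$. The influence function is $\phi_0(x)=T_1(x-\theta_0)$, with variance $\sigma_0^2$ and sample mean $\mathbb P_n\phi_0$.

### 2.2 Estimator framework

Let $\eta_n\in\mathbb R^p$ be a pilot estimate of $\theta_0$ from an independent sample. We condition on it and treat it as deterministic until Section 5. Put $k=\lceil2\log_2n\rceil$, and let $F$ be the Taylor polynomial of $T$ of degree $k$ at $\eta_n$. If $T$ is not analytic at $\eta_n$, set $F=0$. We assume throughout that $4k\le n$.

### 2.3 Bootstrap framework

Draw $\varphi_1,\dots,\varphi_n$ independently from the density $(1+\cos\varphi)/(2\pi)$ on $[-\pi,\pi]$, and set $\omega_i=2e^{\mathrm i\varphi_i}$. Independently draw $\Gamma\sim\mathrm{Gamma}(n+1,1)$. With $E^*$ denoting expectation over these draws,
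$$
E^*\omega_i=1,\qquad E^*\omega_i^j=0\quad(j\ge2),\qquad E^*\Gamma^{-j}=1/(n)_j\quad(j\le n).\tag{1}
$$
The bootstrap replicate is
$$
\psi_n^*=F(\theta_n^*),\qquad \theta_n^*=\eta_n+\Gamma^{-1}\sum_{i=1}^n\omega_i(W_i-\eta_n).
$$
Our estimator and its variance estimator are
$$
\psi_n=E^*\psi_n^*,\qquad V_n=-E^*(\psi_n^*-\psi_n)^2.\tag{2}
$$
The square in (2) is the complex square, not the squared modulus.

Efron's weights have variance close to $1$, so his replicate adds a second copy of the quadratic diagonal term, which must then be subtracted. Here $E^*(\omega_i-1)^2=-1$, so the copy arrives with the opposite sign. This also explains the minus sign in $V_n$.

For a homogeneous polynomial $H$ of degree $j$, let $\check H$ be its symmetric multilinear form, and put
$$
\mathcal UH=\frac1{(n)_j}\sum_{i_1,\dots,i_j\text{ distinct}}\check H[\xi_{i_1},\dots,\xi_{i_j}].
$$
Extend $\mathcal U$ linearly, with $\mathcal U1=1$. The next lemma shows that the cancellation holds at every order.

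**Lemma 2.1.** *For every polynomial $H$ of degree at most $n$, we have $E^*H(\theta_n^*-\theta_0)=\mathcal UH$.*

In particular, $\psi_n$ and $V_n$ are real when $F$ has real coefficients. They are unbiased for $F(\theta_0)$ and $\operatorname{Var}(\psi_n)$, respectively.

## 3 General results

### 3.1 Asymptotic linearity of the estimator

We begin with three conditions.

**(A1)** $T$ is holomorphic on $\{z:\|z-\theta_0\|<1\}$, is real at real points, and satisfies $|T(z)-\psi_0|\le1$ on this ball.

**(A2)** $\|\eta_n-\theta_0\|\le1/8$.

**(A3)** $w^2\le n/400$, and $\nu\le\bar\nu$ for a constant $\bar\nu$.

**Theorem 3.1.** *Suppose (A1)–(A3) hold, and put $\rho_n^2=(w^2+\log n)/n$. Let $\hat\sigma_n^2$ be the sample variance of $\phi_0(W_1),\dots,\phi_0(W_n)$. There are $C$ and $n_0$, depending only on $\bar\nu$, such that for $n\ge n_0$,*
$$
|E\psi_n-\psi_0|\le n^{-2},\qquad nE(\psi_n-\psi_0-\mathbb P_n\phi_0)^2\le C\rho_n^2,\qquad E|nV_n-\hat\sigma_n^2|\le C\rho_n .
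$$

Thus $\psi_n$ is root-$n$ consistent under (A1)–(A3). If $w^2=o(n)$, it is asymptotically linear with the nonparametric efficient influence function.

We now discuss the conditions. The radius and the bound in (A1) can be arranged by rescaling the norm and $T$. Condition (A2) does not ask the pilot to be consistent, which matters because the pilots available in proportional dimension are not. Condition (A3) involves only the covariance of $W$.

The proof rests on the following comparison. Let $G'$ be an independent copy of $G$, and put $\zeta=(G+\mathrm iG')/\sqrt n$.

**Lemma 3.2.** *Every polynomial $H$ with real coefficients and degree at most $n/2$ satisfies $E(\mathcal UH)^2\le E|H(\zeta)|^2$.*

The usual bound for a degenerate $U$-statistic of order $j$ treats all $j!$ orderings of its arguments alike. The resulting factor $j!$ costs powers of $\log n$ when $j$ is of order $\log n$. Lemma 3.2 absorbs this factor into a Gaussian moment, which is controlled by the concentration of $\|\zeta\|$.

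### 3.2 Consistency of bootstrap confidence intervals

When $w^2\asymp n$, terms of every order can contribute to the limit distribution. We need two further conditions. Call a random vector a *hybrid mean* if it is $n^{-1}$ times a sum of at most $n$ independent vectors, each distributed as $\xi$ or as $G$.

**(B1)** There are $q\in(2,3]$ and constants $K_1,K_2,\dots$, not depending on $n$, with the following property. Each $T_j$ can be written as $T_j(z)=M_j[z,\dots,z]$ for a multilinear form $M_j$, not necessarily symmetric, such that
$$
\|M_j[\Xi_1,\dots,\Xi_j]\|_{L_q}\le K_j
$$
whenever the $\Xi_a$ are independent, one of them is distributed as $\xi$ or $G$, and the others are hybrid means.

**(B2)** $\liminf_n\sigma_0^2>0$.

**Theorem 3.3.** *Suppose (A1)–(A3) and (B1)–(B2) hold. Then $s_n^2=n\operatorname{Var}(\psi_n)$ is bounded away from zero and infinity for large $n$, and*
$$
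\sqrt n(\psi_n-\psi_0)/s_n\rightsquigarrow\mathcal N(0,1),\qquad nV_n/s_n^2\to1\ \text{in probability}.
$$
*Consequently the bootstrap Wald interval*
$$
\psi_n\pm z_{1-\alpha/2}\,(V_n\vee0)^{1/2}\tag{3}
$$
*has asymptotic level $1-\alpha$.*

Condition (B1) is a Lyapunov condition. It is used only at fixed orders, so $K_j$ may grow arbitrarily fast with $j$. Theorem 3.3 does not assert that $s_n^2-\sigma_0^2\to0$. The bootstrap variance accounts for the variance of the remainder as well as that of the linear term.

## 4 Calculations for second-moment matrices

We now take $W=ZZ^\top$ for a random vector $Z$, and identify $\mathbb C^p$ with the complex symmetric matrices. Put $S=E(ZZ^\top)$. For $q\ge2$, let $\mathscr P(\kappa,q)$ be the set of laws such that
$$
\|a^\top Z\|_{L_{2q}}\le\kappa\|a^\top Z\|_{L_2}\quad\text{for all real }a.
$$
The case $q=2$ is bounded kurtosis. A *chain form* is a multilinear form
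$$
M[\Delta_1,\dots,\Delta_j]=u_0^\top\Delta_1A_1\Delta_2\cdots A_{j-1}\Delta_ju_1,
$$
where the complex vectors $u_0,u_1$ and matrices $A_a$ have Euclidean and operator norms at most one.

**Lemma 4.1.** *Suppose the law of $Z$ is in $\mathscr P(\kappa,q)$ and $\|S\|_{\rm op}=1$. Put $r=\operatorname{tr}S$.*

*(i) For the operator norm, $\nu\le\kappa^4$ and $w\le4\kappa^2\sqrt r$.*

*(ii) If $q\in(2,3]$ and $r\le n$, every chain form satisfies the bound in (B1), with a constant depending only on $\kappa$ and its order. So does every product of chain forms in separate arguments.*

The next lemma supplies a pilot. It uses a standard trimming argument; sharper results of this type are given by Oliveira and Rico (2024).

**Lemma 4.2.** *There are $C_\kappa,c_\kappa>0$ and an estimator $\tilde S$ with the following property. Given $m\ge C_\kappa\dim Z$ observations from a law in $\mathscr P(\kappa,2)$, it satisfies $\frac{15}{16}S\preceq\tilde S\preceq\frac{17}{16}S$ with probability at least $1-e^{-c_\kappa m}$.*

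## 5 Applications of the general theory

### 5.1 Projection parameters

We observe $N$ IID copies of $Z=(X,Y)\in\mathbb R^d\times\mathbb R$, with $S$ nonsingular. The covariates may include an intercept. Put $\Sigma=E(XX^\top)$ and $\varepsilon=Y-X^\top\beta$. For $c\ne0$ the target is $\psi_0=c^\top\beta$, which corresponds to $T(A)=c^\top A_{XX}^{-1}A_{XY}$. Define
$$
\phi(Z)=c^\top\Sigma^{-1}X\varepsilon,\qquad\sigma^2=E\phi(Z)^2,\qquad\lambda^2=E(\varepsilon^2)\,c^\top\Sigma^{-1}c .
$$
Here $\sigma^2$ is the sandwich variance, and $\sigma\le\kappa^2\lambda$ on $\mathscr P(\kappa,2)$. We use $m=\lceil\sqrt{Nd}\,\rceil$ observations for the pilot in Lemma 4.2, and the other $n=N-m$ in (2).

**Proposition 5.1.** *For every $\kappa$ there is $\gamma_0>0$ such that the following hold as $N\to\infty$ with $d\le\gamma_0N$, uniformly over the stated laws and over $c$.*

*(i) On $\mathscr P(\kappa,2)$, we have $\psi_n-\psi_0=O_P(\lambda N^{-1/2})$. If $d=o(N)$, then*
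$$
\psi_n-\psi_0=\frac1N\sum_{i=1}^N\phi(Z_i)+o_P(\lambda N^{-1/2}).
$$

*(ii) Fix $q>2$ and $b>0$. Over laws in $\mathscr P(\kappa,q)$ with $\sigma\ge b\lambda$, the interval (3) has asymptotic level $1-\alpha$ and length $O_P(\sigma N^{-1/2})$. If $d=o(N)$, then $NV_n/\sigma^2\to1$ in probability.*

There is no restriction on the condition number of $\Sigma$ or the size of $\beta$. The condition $\sigma\ge b\lambda$ holds, for example, if $E(\varepsilon^2\mid X)\ge b^2E(\varepsilon^2)$.

Both dimension conditions have the right order. This follows from a classical fact about the Gaussian linear model, which we record for completeness.

**Proposition 5.2.** *Let $X\sim\mathcal N(0,I_d)$ and $\varepsilon\sim\mathcal N(0,1)$ be independent, and let $Y=X^\top\beta+\varepsilon$. If $d\le N$, then every estimator $\tilde\psi$ and every $t>0$ satisfy*
$$
\inf_\beta P_\beta\big(\sqrt N|\tilde\psi-\beta_1|\le t\big)\le P\big(|g|\le t\,(\chi^2_{N-d+1}/N)^{1/2}\big),
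$$
*where $g$ is standard normal and independent of the chi-squared variable. If $d>N$, the left side is zero.*

These laws belong to $\mathscr P(\kappa,q)$ once $\kappa\ge\|g\|_{L_{2q}}$, and they have $\sigma=\lambda=1$ for the first coefficient. Hence, if $\limsup d/N>0$, no estimator satisfies the expansion in Proposition 5.1(i) uniformly. If $\liminf d/N\ge1$, no estimator is uniformly root-$N$ consistent.

### 5.2 Principal components

Now let $Z\in\mathbb R^d$ have mean zero, with $d$ arbitrary. Suppose $\operatorname{tr}S/\|S\|_{\rm op}\le r$ for a known $r$. Suppose also that the $l$th largest eigenvalue $\mu$ is simple and at distance at least $\varrho\|S\|_{\rm op}$ from the others, for a constant $\varrho\in(0,1]$.

Let $e$ be the unit eigenvector for $\mu$. We fix its sign by requiring $v^\top e\ge1/2$ for a given unit vector $v$. By conditioning, $v$ may be taken to be the $l$th eigenvector of the pilot. For a unit vector $c$, the target is $\psi_0=c^\top e$, and $T$ is the same function of a matrix near $S$. Put
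$$
\phi(Z)=(e^\top Z)\,c^\top(\mu I-S)^+Z,\qquad\sigma^2=E\phi(Z)^2,
$$
where $^+$ denotes the pseudoinverse. We apply the estimator of Oliveira and Rico (2024) to $m=\lceil\sqrt{Nr}\,\rceil$ observations to obtain the pilot.

**Proposition 5.3.** *Both parts of Proposition 5.1 hold for this target, with $d$ replaced by $r$, with $\lambda=1$, and with $\gamma_0$ depending only on $\kappa$ and $\varrho$.*

This gives efficient estimation under the condition $r=o(N)$ of Koltchinskii et al. (2020), with Gaussianity replaced by bounded kurtosis. Part (ii) also gives valid intervals when the effective rank is a small multiple of $N$.

## 6 Conclusion

Misspecification and heavy tails do not change the order of the dimension that inference on a regression coefficient can tolerate. As in the Gaussian linear model, efficiency requires exactly $d=o(N)$, and root-$N$ intervals persist into the proportional regime.

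Three questions remain. Our constant $\gamma_0$ is small, and we do not know the largest ratio $d/N$ at which root-$N$ inference is possible for a given kurtosis. We have treated bootstrap expectations as exact, and make no claim about the cost of computing them or the pilots. Finally, our results are asymptotic, and we have not studied finite-sample performance numerically.

# Supplementary Material

## A Proof of results in Section 2

**Proof of Lemma 2.1.** By linearity it suffices to take $H(z)=H_0(z+a)$, where $a=\theta_0-\eta_n$ and $H_0$ is homogeneous of degree $j$. Then $H(\theta_n^*-\theta_0)=H_0(\theta_n^*-\eta_n)$. On expanding this expression, (1) shows that every term with a repeated index has bootstrap mean zero. Hence
$$
E^*H(\theta_n^*-\theta_0)=\frac1{(n)_j}\sum_{\text{distinct}}\check H_0[\xi_{i_1}+a,\dots,\xi_{i_j}+a]
=\sum_{l=0}^j\binom jl\frac1{(n)_l}\sum_{\text{distinct}}\check H_0[\xi_{i_1},\dots,\xi_{i_l},a,\dots,a].
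$$
The right side is $\mathcal UH$. ∎

## B Proof of results in Section 3

We use three standard facts. In the first two, $g$ is a standard Gaussian vector of any dimension.

**(F1)** If $f$ is a complex-valued polynomial, then $\|f(g)-Ef(g)\|_{L_s}\le C\|\,|\nabla f(g)|\,\|_{L_s}$ for $s\in\{2,4\}$. If $f$ is real and 1-Lipschitz, then $\|f(g)-Ef(g)\|_{L_s}\le C\sqrt s$ for all $s\ge1$.

**(F2)** (Chatterjee, 2009, Theorem 2.2.) If $f$ is a real polynomial, the total variation distance from $f(g)$ to the normal law with the same mean and variance is at most
$$
2\sqrt5\,\|\,|\nabla f(g)|\,\|_{L_4}\,\big\|\,\|\nabla^2f(g)\|_{\rm op}\big\|_{L_4}\big/\operatorname{Var}f(g).
$$

**(F3)** (Marcinkiewicz–Zygmund.) Independent centered Euclidean vectors $Y_i$ satisfy $\|\,|\sum Y_i|\,\|_{L_q}\le C(\sum\|\,|Y_i|\,\|_{L_q}^2)^{1/2}$ for $2\le q\le3$.

Write $G=Lg$, where $LL^\top=\operatorname{Cov}(W)$. For every real unit vector $u$, duality gives
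$$
\|Lu\|\le\sqrt\nu.\tag{4}
$$
For a real homogeneous polynomial $H$ of degree $j$, let $h$ be the symmetric coefficient tensor of $x\mapsto H(Lx)$. Write $|h|^2$ for the sum of its squared entries.

**Proof of Lemma 3.2.** Let $H$ be homogeneous of degree $j\ge1$. By independence and multilinearity, $E\check H[\xi_1,\dots,\xi_j]^2=|h|^2$. Terms of $\mathcal UH$ with different index sets are orthogonal, so
$$
E(\mathcal UH)^2=j!\,|h|^2/(n)_j.\tag{5}
$$
If $x=g_1+\mathrm ig_1'$ for independent standard normal $g_1,g_1'$, then $Ex^a\bar x^b=2^aa!\,1\{a=b\}$. Expanding in monomials gives
$$
E|H(\zeta)|^2=(2/n)^jj!\,|h|^2 .
$$
This is at least (5), because $(n)_j\ge(n/2)^j$ for $j\le n/2$. Terms of different degrees are orthogonal on both sides, so the inequality extends to all $H$. ∎

For $1\le J\le k$, put
$$
Q=T_1+\dots+T_J,\qquad V_{n,J}=(\mathcal UQ)^2-\mathcal U(Q^2),\qquad\tau=4\big\|\,\|\zeta\|\,\big\|_{L_{4k}},\qquad\delta_J=J\tau^J+n^{-1}.
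$$

**Lemma B.1.** *Under (A1)–(A3), for $n\ge n_0$ we have $\tau\le\min(1/2,C\rho_n)$, $|E\psi_n-\psi_0|\le n^{-2}$, and*
$$
\sqrt n\|Q(\zeta)\|_{L_4}\le C,\qquad\sqrt n\|\psi_n-\psi_0-\mathcal UQ\|_{L_2}\le C\delta_J,\qquad nE|V_n-V_{n,J}|\le C\delta_J.
$$
*The constants depend only on $\bar\nu$.*

**Proof.** By (4), the map $g\mapsto\|Lg\|$ is $\sqrt\nu$-Lipschitz. So (F1) gives
$$
\tau\le8(w+C\sqrt{\nu k})/\sqrt n .
$$
Since $8w/\sqrt n\le2/5$, the claim about $\tau$ follows.

Subtracting a constant from $T$, we may assume $\psi_0=0$. Cauchy's estimate gives $|T_j(z)|\le\|z\|^j$. By (A2), $|T|\le1$ on the ball of radius $7/8$ about $\eta_n$. If $\|z\|\le1/4$, then $\|\theta_0+z-\eta_n\|\le3/8$, and therefore
$$
|F(\theta_0+z)-T(\theta_0+z)|\le\sum_{j>k}(3/7)^j\le2^{-k}\le n^{-2}.
$$
Let $F_j$ be the homogeneous terms of $z\mapsto F(\theta_0+z)$. Another application of Cauchy's estimate gives $|F_0|\le n^{-2}$ and
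$$
|F_j(z)-T_j(z)|\le n^{-2}(4\|z\|)^j,\qquad|F_j(z)|\le2(4\|z\|)^j\qquad(j\ge1).\tag{6}
$$
By Lemma 2.1, $E\psi_n=F_0$, which proves the bias bound.

Next let $H$ be homogeneous of degree $1\le j\le k$, with $|H(z)|\le A(4\|z\|)^j$. Cauchy's estimate on a circle of radius $\|z\|/j$ gives $\|DH(z)\|\le CjA(4\|z\|)^{j-1}$. Regard $H(\zeta)$ as a function of the underlying standard Gaussian vectors. It has mean zero, and by (4) its gradient has length at most $C\sqrt{\nu/n}\,\|DH(\zeta)\|$. Hence (F1) yields
$$
\|H(\zeta)\|_{L_4}\le CAj\tau^{j-1}n^{-1/2}.\tag{7}
$$

Write $\sum_{j=1}^kF_j=Q+R$. Apply (7) to $T_j$ and $F_j-T_j$ for $j\le J$, and to $F_j$ for $j>J$. By (6) and $\tau\le1/2$,
$$
\sqrt n\|Q(\zeta)\|_{L_4}\le C,\qquad\sqrt n\|R(\zeta)\|_{L_4}\le C\delta_J.\tag{8}
$$

Lemma 2.1 gives $\psi_n=F_0+\mathcal UQ+\mathcal UR$. The bound for $\psi_n$ now follows from (8) and Lemma 3.2.

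Lemma 2.1 also gives $V_n=\{\mathcal U(Q+R)\}^2-\mathcal U\{(Q+R)^2\}$. Therefore
$$
V_n-V_{n,J}=\mathcal UR\cdot\mathcal U(2Q+R)-\mathcal U\{R\,(2Q+R)\}.
$$
All degrees here are at most $2k\le n/2$. By Lemma 3.2 and the Cauchy–Schwarz inequality, each term has $L_1$ norm at most $\|R(\zeta)\|_{L_4}\|(2Q+R)(\zeta)\|_{L_4}$. This is at most $C\delta_J/n$ by (8). ∎

**Proof of Theorem 3.1.** Apply Lemma B.1 with $J=1$. Then $\mathcal UQ=\mathbb P_n\phi_0$ and $\delta_1\le C\rho_n$. Also
$$
V_{n,1}=(\mathbb P_n\phi_0)^2-\frac1{n(n-1)}\sum_{i\ne l}\phi_0(W_i)\phi_0(W_l)=\frac{\hat\sigma_n^2}n.\qquad∎
$$

**Proof of Theorem 3.3.** Fix $J$. In Steps 1–3, constants may depend on $J$. We study the pair
$$
\Lambda=\big(\sqrt n\,\mathcal UQ,\ n\,\mathcal U(Q^2)\big),
$$
which determines $nV_{n,J}=\Lambda_1^2-\Lambda_2$. Taking real parts, we may assume that the forms $M_j$ are real on real arguments.

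*Step 1: replacement by Gaussian data.* First suppose that all arguments of $M_l$ are independent hybrid means. Condition on all but the first, and apply (F3) and (B1). This gives
$$
\|M_l[\Xi_1,\dots,\Xi_l]\|_{L_q}\le Cn^{-1/2}.\tag{9}
$$

Now replace $\xi_1,\dots,\xi_n$ one at a time by independent copies $G_1,\dots,G_n$ of $G$. At the $i$th replacement, $\Lambda$ has the form $\Lambda^{(i)}+B_i(x)$, where $x$ is the $i$th observation. The map $B_i$ is linear, and $(\Lambda^{(i)},B_i)$ depends only on the other observations. We claim that
$$
\|\,|B_i(x)|\,\|_{L_q}\le Cn^{-1/2}\qquad\text{for }x=\xi_i\text{ and }x=G_i.\tag{10}
$$

Each coordinate of $B_i(x)$ is a sum of boundedly many terms. In each term, one argument of a form of some order $t$ equals $x$, and the other $t-1$ are summed over distinct indices. Give every index other than $i$ an independent uniform label in $\{1,\dots,t-1\}$. Insert in the $a$th free argument the sum of the observations with label $a$. The sum over distinct indices is $(t-1)^{t-1}$ times the expectation of the result over the labels. Given the labels, the inserted sums are $n$ times independent hybrid means.

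For the first coordinate, the form is $M_j$ and its coefficient is $\sqrt n/(n)_j$. By Jensen's inequality and (B1), the term has $L_q$ norm at most $C\sqrt n\,n^{j-1}/(n)_j\le Cn^{-1/2}$.

For the second coordinate, the form is a product of $M_j$ and $M_l$, with coefficient $n/(n)_{j+l}$. Given the labels, the two factors are independent. The factor containing $x$ is bounded by (B1), and the other by (9). So the term has $L_q$ norm at most $Cn\cdot n^{j+l-1}n^{-1/2}/(n)_{j+l}\le Cn^{-1/2}$. This proves (10).

Let $\chi:\mathbb R^2\to\mathbb R$ be bounded with bounded derivatives up to order three. Expand $\chi$ to second order about $\Lambda^{(i)}$. The first two conditional moments of $B_i(\xi_i)$ and $B_i(G_i)$ agree, and the Taylor remainder is at most $C|B_i(x)|^q$. By (10), all $n$ replacements together change $E\chi(\Lambda)$ by at most $Cn^{1-q/2}$, which tends to zero.

*Step 2: reduction to the Gaussian mean.* Suppose now that the data are $G_i=Lg_i$, and put $g=n^{-1/2}\sum_ig_i$. Let $g'$ be an independent copy of $g$, and take $\zeta=L(g+\mathrm ig')/\sqrt n$. Write $E'$ for expectation over $g'$, and set $\mathcal WH=E'H(\zeta)$.

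Let $H$ be homogeneous of degree $j$. Then $\mathcal WH$ is obtained from $H(Lg/\sqrt n)$ by replacing each power of a coordinate of $g$ with the corresponding Hermite polynomial. Orthogonality of the Hermite polynomials gives $E(\mathcal WH)^2=j!\,|h|^2/n^j$. Integrating by parts once in each of $g_1,\dots,g_j$ gives
$$
E(\mathcal UH\cdot\mathcal WH)=E\big(\check H[G_1,\dots,G_j]\,\mathcal WH\big)=j!\,|h|^2/n^j .
$$
Together with (5), these identities yield
$$
E(\mathcal UH-\mathcal WH)^2=\{1-(n)_j/n^j\}\,E(\mathcal UH)^2\le(j^2/n)\,E(\mathcal UH)^2.
$$
By Lemmas 3.2 and B.1, $\Lambda$ is bounded in $L_2$. Applying the last display to the homogeneous terms of $Q$ and $Q^2$, we obtain
$$
\Lambda=(E'\Phi,\ E'\Phi^2)+o_{L_2}(1),\qquad\text{where }\Phi=\sqrt n\,Q(\zeta).\tag{11}
$$

*Step 3: the Gaussian limit.* Put
$$
f(g)=E'\Phi,\qquad\mathcal V(g)=f(g)^2-E'\Phi^2=-E'(\Phi-E'\Phi)^2,\qquad s_{n,J}^2=Ef(g)^2.
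$$
Both $f$ and $\mathcal V$ are real polynomials. Since $Q$ has no constant term, $E\Phi=E\Phi^2=0$. Hence $Ef=0$ and $E\mathcal V=s_{n,J}^2$. Orthogonality across degrees gives $s_{n,J}^2\ge\sigma_0^2$.

By Cauchy's estimate, $\|DQ(z)\|$ and $\|D^2Q(z)\|$ are at most $C(1+\|z\|)^J$. Let $\Upsilon=(1+\|\zeta\|)^J$, which has bounded moments of every fixed order. By (4), derivatives along real unit directions of $g$ or $g'$ satisfy
$$
|\partial_u\Phi|\le C\Upsilon,\qquad|\partial_u\partial_{u'}\Phi|\le Cn^{-1/2}\Upsilon.\tag{12}
$$
It follows from (F2) and (B2) that $f(g)$ is within $Cn^{-1/2}$ of $\mathcal N(0,s_{n,J}^2)$ in total variation.

For a unit direction $u$ of $g$,
$$
\partial_u\mathcal V=-2E'\{(\Phi-E'\Phi)(\partial_u\Phi-E'\partial_u\Phi)\}.
$$
Apply the Cauchy–Schwarz inequality, and then (F1) in $g'$ to each factor. By (12), $|\nabla\mathcal V|\le Cn^{-1/2}E'\Upsilon^2$. Applying (F1) in $g$ now gives $\operatorname{Var}\mathcal V\le C/n$.

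*Step 4: removing the truncation.* The second moment of $\mathcal UQ$ is the same for the original and the Gaussian data. So (11) and Lemma B.1 show that $s_n$ is bounded and that
$$
\limsup_n|s_n-s_{n,J}|\le CJ2^{-J},
$$
with $C$ free of $J$.

Given any subsequence, choose a further one along which $s_n\to s$ and $s_{n,J}\to s_J$ for every $J$. Then $s_J\to s$ as $J\to\infty$, and $s>0$ by (B2). Steps 1–3 show that, for the original data and each $J$,
$$
(\sqrt n\,\mathcal UQ,\ nV_{n,J})\rightsquigarrow(s_Jg_0,\ s_J^2),
$$
where $g_0$ is standard normal. By Lemma B.1, the $L_1$ distance from this pair to $(\sqrt n(\psi_n-\psi_0),nV_n)$ has limit superior at most $CJ2^{-J}$. Letting $J\to\infty$ gives
$$
\big(\sqrt n(\psi_n-\psi_0),\ nV_n\big)\rightsquigarrow(sg_0,\ s^2).
$$
Since the initial subsequence was arbitrary, the theorem follows. ∎

## C Proof of results in Section 4

**Proof of Lemma 4.1.** For a complex vector $u$, separating real and imaginary parts gives $\|u^\top Z\|_{L_{2q}}\le\kappa|u|$. Summing over coordinates gives $\|\,|Z|\,\|_{L_{2q}}\le\kappa\sqrt r$.

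(i) A linear functional of norm at most one extends to all complex matrices. By the singular value decomposition, it is a convex combination of maps $\Delta\mapsto u_0^\top\Delta u_1$ with $|u_0|,|u_1|\le1$. Each of these has variance at most $\kappa^4$ at $ZZ^\top$. So $\nu\le\kappa^4$.

For real $u,u'$ in the unit ball,
$$
E(u^\top Gu-u'^\top Gu')^2\le E\big[\{(u-u')^\top Z\}^2\{(u+u')^\top Z\}^2\big]\le4\kappa^4|S^{1/2}(u-u')|^2.
$$
The Sudakov–Fernique inequality gives $E\sup_uu^\top Gu\le2\kappa^2E|S^{1/2}g|\le2\kappa^2\sqrt r$. The same bound holds for $-G$. Adding the two bounds proves the claim about $w$.

(ii) For complex $u,u'$, Hölder's inequality gives
$$
\|u^\top\xi u'\|_{L_q}\le2\kappa^2|u||u'|,\qquad\|\,|\xi u|\,\|_{L_q}\le2\kappa^2\sqrt r\,|u|.\tag{13}
$$
The same bounds hold for $G$ up to a universal factor, because second moments agree and Gaussian moments are equivalent. By (F3), a hybrid mean $\Xi$ therefore satisfies
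$$
\|\,|\Xi u|\,\|_{L_q}\le C\kappa^2\sqrt{r/n}\,|u|\le C\kappa^2|u|.\tag{14}
$$

Write the chain form as $U^\top\Xi_aU'$, where $\Xi_a$ is the argument distributed as $\xi$ or $G$. The vectors $U$ and $U'$ are independent of each other and of $\Xi_a$. Each is obtained from a vector of length at most one by applying contractions and independent hybrid means. Repeated conditioning and (14) bound $\|\,|U|\,\|_{L_q}$ and $\|\,|U'|\,\|_{L_q}$. The first inequality in (13) then gives the bound in (B1).

A chain form in hybrid means alone is bounded by the argument for (9). The claim for products follows by independence of the factors. ∎

**Proof of Lemma 4.2.** Choose $\delta$ so that $2\kappa^2\sqrt{2\delta}=1/17$. Let $P_m$ be the empirical distribution. The sets $\{z:(a^\top z)^2>t\}$ form a class with VC dimension at most $C\dim Z$. By the VC bound and the bounded differences inequality, $|P_m-P|\le\delta$ on this class with probability at least $1-e^{-c_\kappa m}$, provided $m\ge C_\kappa\dim Z$. We work on this event.

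Define
$$
\hat v(a)=\int_0^\infty\big[P_m\{(a^\top Z)^2>t\}-\delta\big]_+\,dt .
$$
Then $\hat v(a)\le a^\top Sa$. By Markov's inequality,
$$
a^\top Sa-\hat v(a)\le\int_0^\infty\min\{2\delta,\ \kappa^4(a^\top Sa)^2t^{-2}\}\,dt=\tfrac1{17}\,a^\top Sa .
$$
Hence $S$ belongs to the closed convex set of symmetric matrices $A$ with $\hat v(a)\le a^\top Aa\le\frac{17}{16}\hat v(a)$ for all $a$. Let $\tilde S$ be the element of this set with least Frobenius norm, or the identity if the set is empty. On the event above, $\frac{16}{17}S\preceq\tilde S\preceq\frac{17}{16}S$. ∎

## D Proof of results in Section 5

**Proof of Proposition 5.1.** Let $K$ be the matrix for which $KZ=(\Sigma^{-1/2}X,\ \varepsilon/\|\varepsilon\|_{L_2})$. Then $KSK^\top=I$, and the law of $KZ$ satisfies the same moment condition as that of $Z$. Use the norm $\|\Delta\|=2\|K\Delta K^\top\|_{\rm op}$. Let $\Delta_{11}$ and $\Delta_{12}$ be the covariate block and the covariate–outcome block of $K\Delta K^\top$.

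For $A=S+\Delta$,
$$
A_{XX}=\Sigma^{1/2}(I+\Delta_{11})\Sigma^{1/2},\qquad A_{XY}-A_{XX}\beta=\|\varepsilon\|_{L_2}\Sigma^{1/2}\Delta_{12}.
$$
With $u=\Sigma^{-1/2}c/|\Sigma^{-1/2}c|$, it follows that
$$
\frac{T(S+\Delta)-T(S)}\lambda=u^\top(I+\Delta_{11})^{-1}\Delta_{12}=\sum_{j\ge1}(-1)^{j-1}u^\top\Delta_{11}^{j-1}\Delta_{12}.
$$
Dividing $T$ by $\lambda$ divides $\psi_n$ by $\lambda$ and $V_n$ by $\lambda^2$. So it suffices to check the conditions for $T/\lambda$.

The last display gives (A1) and $\phi_0=\phi/\lambda$. Lemma 4.1(i) gives $\nu\le4\kappa^4$ and $w^2\le64\kappa^4(d+1)$. If $\gamma_0$ is small enough, then for large $N$ we have $n\ge N/2$, $m\ge C_\kappa(d+1)$, and (A3). Since $m\to\infty$, Lemma 4.2 gives (A2) with probability tending to one.

Conditionally on the pilot, Theorem 3.1 proves the first claim of (i). If $d=o(N)$, then $\rho_n\to0$ and $m/N\to0$. The averages of $\phi$ over the $n$ and the $N$ observations then differ by $o_P(\sigma N^{-1/2})$, which proves the second claim.

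For (ii), each term of the series is a chain form in $K\Delta K^\top$. Lemma 4.1(ii), with $q$ replaced by $\min(q,3)$, gives (B1). The assumption $\sigma\ge b\lambda$ gives (B2). Theorem 3.3 applies along every sequence of pilots satisfying (A2), so the statements on coverage and length hold unconditionally. Finally, if $d=o(N)$, Theorem 3.1 gives $s_n^2-\sigma_0^2\to0$, and hence $NV_n/\sigma^2\to1$ in probability. ∎

**Proof of Proposition 5.2.** Let $\mathbf X$ be the design matrix, and give $\beta$ the prior $\mathcal N(0,a^2I)$. The posterior law of $\beta_1$ is normal with variance
$$
v_a=\big[(\mathbf X^\top\mathbf X+a^{-2}I)^{-1}\big]_{11}.
$$
Among intervals of a given length, the one centered at the posterior mean has the largest posterior probability. So the infimum in the proposition is at most $P\{|g|\le t/\sqrt{Nv_a}\}$.

Let $a\to\infty$. If $d\le N$, then $1/v_a$ converges to the squared distance from the first column of $\mathbf X$ to the span of the others. This has the $\chi^2_{N-d+1}$ law. If $d>N$, then $1/v_a\to0$ almost surely. Dominated convergence completes the proof. ∎

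**Proof of Proposition 5.3.** Rescale so that $\|S\|_{\rm op}=1$, and use the norm $\|\Delta\|=64\|\Delta\|_{\rm op}/\varrho$. On the circle $|z-\mu|=\varrho/2$, the resolvent $R_z=(zI-S)^{-1}$ has operator norm at most $2/\varrho$. For $\|\Delta\|<1$, define
$$
\Pi(\Delta)=\frac1{2\pi\mathrm i}\oint(zI-S-\Delta)^{-1}dz=ee^\top+\sum_{j\ge1}\frac1{2\pi\mathrm i}\oint R_z(\Delta R_z)^j\,dz.\tag{15}
$$
Then $\|\Pi(\Delta)-ee^\top\|_{\rm op}\le\sum_{j\ge1}32^{-j}=1/31$.

For real $\Delta$, the matrix $\Pi(\Delta)$ is the projector onto the $l$th eigenvector of $S+\Delta$. Hence
$$
T(S+\Delta)=c^\top\Pi(\Delta)v\big/\{v^\top\Pi(\Delta)v\}^{1/2}.
$$
Since $(v^\top e)^2\ge1/4$, the right side is holomorphic and bounded by $3$ on $\|\Delta\|<1$. Thus $T/4$ satisfies (A1). First-order perturbation gives $T_1(\Delta)=c^\top(\mu I-S)^+\Delta e$, so the influence function of $T$ is $\phi$.

By (15), each $T_j$ is a finite sum of integrals of products of chain forms. The total mass of the coefficients is bounded in terms of $j$ and $\varrho$. Lemma 4.1 and Minkowski's inequality therefore give (A3) when $\gamma_0$ is small, and (B1) when $q>2$.

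It remains to check (A2). Oliveira and Rico (2024) construct an estimator $\tilde S$ with the following property. For a mean-zero law in $\mathscr P(\kappa,2)$ with effective rank at most $r$, and for $t\ge1$ and $m\ge C_\kappa(r+t)$,
$$
\|\tilde S-S\|_{\rm op}\le C_\kappa\|S\|_{\rm op}\sqrt{(r+t)/m}
$$
with probability at least $1-2e^{-t}$. Take $t=\sqrt m$. Since $r/m\le\sqrt{\gamma_0}$, condition (A2) holds with probability tending to one when $\gamma_0$ is small. The conclusions now follow from Theorems 3.1 and 3.3, exactly as in the proof of Proposition 5.1. ∎
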